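\documentclass{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ker}{Ker}

\title[Tate--Shafarevich groups over local rings]
	{Finiteness of Tate--Shafarevich groups over two-dimensional local rings}
\author{Claude}
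\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	Let $K$ be the fraction field of a two-dimensional complete normal local domain
	of mixed characteristic with finite residue field, such as $\Z_{p}[[t]]$.
	We prove that the Tate--Shafarevich group of every abelian variety over $K$,
	formed with the divisorial valuations, is finite.
	The reduction is arbitrary and the $p$-primary part is included.
	For the larger group formed with the height one primes alone,
	we prove that the $n$-torsion is finite for every $n$,
	and that its finiteness for all abelian varieties is equivalent to
	the Tate conjecture for surfaces over finite fields of characteristic $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}

Suzuki's formalism \cite{Suz19} serves two duality theories.
One concerns abelian varieties over complete discrete valuation fields.
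The other, announced there and carried out in \cite{Suz21}, \cite{Suz22},
extends Saito's arithmetic of two-dimensional local rings \cite{Sai86}, \cite{Sai87}.
Its coefficients are Tate twists and $\Gm$.
The two subjects meet in the study of abelian varieties
over the fraction field $K$ of a two-dimensional local ring $A$.
The punctured spectrum of $A$ is a Dedekind scheme with infinitely many closed points,
so $K$ behaves like a global field.
As for global fields, the basic finiteness question concerns the Tate--Shafarevich group.

We study this question when $A$ has mixed characteristic $(0, p)$ and finite residue field.
Even the finiteness of the $p$-torsion is not formal.
Over a number field it follows from the finiteness of the Selmer group.
Here the group $H^{1}(A[1/p], \mu_{p})$ contains the infinite group $A^{\times} / A^{\times p}$,
so the usual descent takes place in an infinite group and gives no bound.
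We instead construct enough rational points to fill a subgroup of finite index in the Selmer group.

\subsection{Main theorems}

Let $A$ be a two-dimensional complete noetherian normal local domain
with maximal ideal $\mm$, finite residue field $k$ of characteristic $p$
and fraction field $K$ of characteristic zero.
Let $P$ be the set of height one primes of $A$.
Let $\Omega$ be the union of $P$ and the set of discrete valuations of $K$
that dominate $A$ and have residue field transcendental over $k$.
These are the \emph{divisorial valuations}.
Write $K_{v}$ for the henselization of $K$ at $v$.
For an abelian variety $B / K$ and $\Sigma = P$ or $\Omega$, set
	\[
		\Sha_{\Sigma}(K, B)
		= \Ker \Bigl( H^{1}(K, B) \to \prod_{v \in \Sigma} H^{1}(K_{v}, B) \Bigr).
	\]
Completions would give the same groups, since torsors under $B$ are smooth.

\begin{Thm} \label{thm: main}
	The group $\Sha_{\Omega}(K, B)$ is finite for every abelian variety $B / K$.
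\end{Thm}

For the larger group $\Sha_{P}$ we prove two statements.

\begin{Thm} \label{thm: torsion}
	The group $\Sha_{P}(K, B)[n]$ is finite for every abelian variety $B / K$
	and every $n \ge 1$, divisible by $p$ or not.
\end{Thm}

\begin{Thm} \label{thm: Tate}
	For a fixed prime $p$, the following are equivalent.
	\begin{enumerate}
		\item \label{item: Tate}
			The Brauer group of every smooth projective surface
			over a finite field of characteristic $p$ is finite
			(that is, the Tate conjecture holds for these surfaces).
		\item \label{item: all}
			The group $\Sha_{P}(K, B)$ is finite for all $A$ and $B$ as above.
		\item \label{item: one}
			For some prime $l \ne p$, the $l$-primary part of $\Sha_{P}$ is finite
			for every abelian variety over the fraction field of $\Z_{p}[[t]]$.
	\end{enumerate}
\end{Thm}

We do not prove the finiteness of $\Sha_{P}$ itself,
which by Theorem \ref{thm: Tate} would settle the Tate conjecture for surfaces.
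Nor do we treat the general perfect residue fields of \cite{Suz19}.

Sections \ref{sec: open}--\ref{sec: torsion} prove Theorem \ref{thm: torsion}.
The key point is that a Selmer class close to zero comes, modulo a power of $p$,
from a local point close to the origin.
Such a local point lifts to $K$.
The closeness is deduced from a theorem of Gabber, Gille and Moret-Bailly \cite{GGMB14}
by means of a Greenberg transform over an imperfect residue field.
Such transforms are developed by Bertapelle and Suzuki \cite{BS20}.
We use only an elementary substitute,
based on the classical description of Cohen rings by Witt vectors.

Sections \ref{sec: Brauer}--\ref{sec: Tate} bound the exponents.
We follow Artin and Grothendieck \cite{Gro68}
in passing from a Jacobian to the Brauer group of a regular model, here of dimension three,
and then to its closed fiber.
For models of $p$-adic varieties, the corresponding steps are due to
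Colliot-Th\'el\`ene and Saito \cite{CTS96}, Saito and Sato \cite{SS14}
and Geisser and Morin \cite{GM22}.
In their setting, line bundles that do not lift from the closed fiber
can make the Brauer group infinite.
In ours, the negativity of the exceptional divisor over $\mm$ prevents this.

Other closely related work is that of Izquierdo.
He studies abelian varieties over function fields of curves over local fields in \cite{Izq17},
and finite modules and tori over two-dimensional local rings in \cite{Izq19}.
See also \cite{ILA21} for homogeneous spaces of linear groups.

\begin{Notation}
	Cohomology is \'etale unless otherwise stated, and $\Br(Y) = H^{2}(Y, \Gm)$.
	For an abelian group $M$, we write $M[n]$ for its $n$-torsion,
	$M\{l\}$ for its $l$-primary part and $V_{l} M$ for its rational Tate module.
	The normalization of $A$ in a finite extension of $K$ is again a ring of the above kind,
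	and we use the letters $P$ and $\Omega$ for it too.
	Such rings are Cohen--Macaulay and have finite divisor class groups (\cite{Lip69}, \cite{Sai86}).
	We fix $x \in \mm$ such that $(p, x)$ is a system of parameters,
	so that $A$ is finite free over $\Z_{p}[[x]]$.
	We denote by $O$ the semi-localization of $A$ at the height one primes containing $p$.
\end{Notation}

\section{An open mapping property}
\label{sec: open}

Fix an integer $c \ge 1$.

\begin{Def} \label{def: Lambda}
	Define $\Lambda = O / p^{c} O = (A / p^{c} A)[1 / x]$.
	We give it the ring topology in which the profinite ring $A / p^{c} A$ is an open subring.
\end{Def}

The ring $\Lambda$ is a finite product of local rings.
Its unit group is open and inversion is continuous.
Hence affine coordinates define a topology on the $\Lambda$-points of any scheme of finite type.

We use the following case of the main theorem of \cite{GGMB14}.
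Let $\kappa$ be a complete discrete valuation field
and $Y' \to Y$ a torsor between $\kappa$-schemes of finite type
under a group scheme of finite type, not necessarily smooth.
Then $Y'(\kappa) \to Y(\kappa)$ is open onto its image.
This applies to every homomorphism of group schemes of finite type over $\kappa$,
since it is a torsor over a closed subgroup of the target.

\begin{Prop} \label{prop: open}
	Let $\varphi \colon \GG \to \HH$ be a homomorphism of group schemes of finite type over $\Lambda$.
	For any neighborhood $V$ of the identity in $\GG(\Lambda)$,
	there is a neighborhood $U$ of the identity in $\HH(\Lambda)$ such that
		\[
			U \cap \varphi(\GG(\Lambda)) \subset \varphi(V).
		\]
\end{Prop}

\begin{proof}
	Put $\kappa = \F_{p}((x))$, $q = p^{c - 1}$ and
		\[
			\Lambda_{0} = (\Z / p^{c} \Z)((x)), \qquad
			\tilde{\Lambda}_{0} = W_{c}(\kappa)[y] / (y^{q} - [x]).
		\]
	We topologize $\tilde{\Lambda}_{0} \cong \kappa^{c q}$ by Witt coordinates.
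	The element $y$ is a unit, and its powers times the compact open subring
	$W_{c}(\F_{p}[[x]])[y]$ form a basis of neighborhoods of zero.
	So $x \mapsto y$ defines a continuous ring homomorphism
	$\sigma \colon \Lambda_{0} \to \tilde{\Lambda}_{0}$.

	The last ghost component $W_{c}(\Lambda_{0}) \to \Lambda_{0}$
	factors through a continuous ring homomorphism
		\[
			W_{c}(\kappa) \to \Lambda_{0}, \qquad
			(a_{0}, \dots, a_{c - 1}) \mapsto \sum_{i} p^{i} \tilde{a}_{i}^{p^{c - 1 - i}},
		\]
	where $\tilde{a}_{i}$ is any lift of $a_{i}$.
	It sends $[x]$ to $x^{q}$.
	It therefore extends to $\rho \colon \tilde{\Lambda}_{0} \to \Lambda_{0}$ with $\rho(y) = x$,
	and $\rho \sigma = \mathrm{id}$ by continuity.
	Set $\tilde{\Lambda} = \Lambda \otimes_{\Lambda_{0}, \sigma} \tilde{\Lambda}_{0}$.
	This ring is finite free over $W_{c}(\kappa)$,
	and we obtain continuous homomorphisms
		\[
			\Lambda \overset{\sigma}{\to} \tilde{\Lambda} \overset{\rho}{\to} \Lambda,
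			\qquad \rho \sigma = \mathrm{id}.
		\]

	We claim that the functor
	$R \mapsto \GG(\tilde{\Lambda} \otimes_{W_{c}(\kappa)} W_{c}(R))$ on $\kappa$-algebras
	is represented by a group scheme of finite type.
	Algebraic groups over fields are quasi-projective,
	so every finite set of points of $\GG_{\tilde{\Lambda}}$ lies in an affine open.
	Hence its Weil restriction to $W_{c}(\kappa)$ exists (\cite[Section 7.6]{BLR90}).
	Next, if $Y$ is of finite presentation over $W_{c}(\kappa)$,
	then $R \mapsto Y(W_{c}(R))$ is represented by a $\kappa$-scheme of finite type.
	For affine $Y$, expand the equations in Witt coordinates.
	These schemes glue because $W_{c}(R) \to R$ has nilpotent kernel.
	This proves the claim; perfectness of $\kappa$ is not needed.

	The topological group of $\kappa$-points of the representing scheme is $\GG(\tilde{\Lambda})$,
	and the same holds for $\HH$.
	By \cite{GGMB14}, there is a neighborhood $\tilde{U}$ of the identity in $\HH(\tilde{\Lambda})$
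	with $\tilde{U} \cap \varphi(\GG(\tilde{\Lambda})) \subset \varphi(\rho^{-1} V)$.
	Put $U = \sigma^{-1} \tilde{U}$.
	If $h \in U \cap \varphi(\GG(\Lambda))$,
	then $\sigma(h) = \varphi(g)$ for some $g \in \rho^{-1} V$.
	Applying $\rho$ gives $h = \varphi(\rho(g)) \in \varphi(V)$.
\end{proof}

\section{Lifting points near a section}
\label{sec: lift}

We keep $c$ and $\Lambda$ as above.
The next proposition supplies the rational points.

\begin{Prop} \label{prop: lift}
	Let $\VV$ be a smooth $O$-scheme with a section $e$.
	Let $A'$ be the normalization of $A$ in a finite extension of $K$,
	and $f_{1}, \dots, f_{r}$ regular functions on $\VV \times_{A} A'$ with $f_{i}(e) = 1$.
	Then there is a neighborhood $V$ of $e$ in $\VV(\Lambda)$
	such that every point of $V$ lifts to some $\gamma \in \VV(O)$
	with $f_{i}(\gamma) \in A'^{\times}$ for all $i$.
\end{Prop}

\begin{proof}
	Since $O$ is semi-local, we may replace $\VV$ by an affine neighborhood of $e$
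	and embed it in an affine space with $e$ as the origin.
	By smoothness, we may further assume that it is defined,
	in coordinates $z = (z_{1}, \dots, z_{d})$ and $w = (w_{1}, \dots, w_{s})$, by equations
		\[
			w_{j} = \Phi_{j}(z, w), \qquad \Phi_{j} \in (z, w)^{2} \subset O[z, w].
		\]
	Indeed, such equations define $\VV$ on an open set $g \ne 0$ with $g(e) = 1$.
	Adjoining a variable with the equation $(1 + w_{s + 1}) g = 1$
	and changing coordinates linearly removes the open condition.

	Represent the $f_{i}$ by polynomials with constant term $1$.
	Choose $h \in \mm \cap O^{\times}$ such that the $h \Phi_{j}$ have coefficients in $A$
	and the $h f_{i}$ have coefficients in $A'$.
	The substitution $(z, w) = h^{2} (z', w')$ turns the equations into
		\[
			w'_{j} = \Psi_{j}(z', w'), \qquad \Psi_{j} \in h A[z', w'],
		\]
	and turns $f_{i}$ into an element of $1 + h A'[z', w']$.
	For each $z' \in A^{d}$, iteration gives a unique solution $w' \in A^{s}$,
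	since $A$ is complete.
	The same holds over $A / p^{c} A$.

	Let $V$ be the set of points whose coordinates $z, w$ lie in $h^{2} (A / p^{c} A)$.
	It is open because $h$ is a unit of $\Lambda$.
	Given a point of $V$, lift its $z'$-coordinates to $A$ and solve for $w'$.
	By uniqueness, the resulting $\gamma$ reduces to the given point.
	It satisfies $f_{i}(\gamma) \in 1 + h A'$.
\end{proof}

\section{Finiteness of the $n$-torsion}
\label{sec: torsion}

Let $B / K$ be an abelian variety and $n \ge 1$.
We first express the Kummer map $\delta$ of $B$ through a homomorphism of algebraic groups.
Choose a finite Galois extension $K' / K$ and an isomorphism $B[n]_{K'} \cong \mu_{n}^{r}$.
Let $A'$ be the normalization of $A$ in $K'$.

\begin{Def} \mbox{}
	\begin{enumerate}
		\item
			Define $T = \Res_{K' / K} \Gm^{r}$ and $T_{0} = (A'^{\times})^{r} \subset T(K)$.
			Let $\iota \colon B[n] \hookrightarrow T[n]$ be the embedding given by adjunction.
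		\item
			Define $G$ to be the quotient of $B \times T$ by $B[n]$,
			embedded by $a \mapsto (a, \iota(a)^{-1})$.
		\item
			Define $\pi \colon G \to B$ by $(b, t) \mapsto n b$
			and $\chi \colon G \to T$ by $(b, t) \mapsto t^{n}$.
	\end{enumerate}
\end{Def}

The kernel of $\pi$ is $T$, so $G$ is a semi-abelian variety.
For any field extension $L / K$, Hilbert's Theorem 90 shows that
$\pi \colon G(L) \to B(L)$ is surjective and $H^{1}(L, T[n]) = T(L) / T(L)^{n}$.
Represent $\gamma \in G(L)$ by a geometric point $(b, t)$ of $B \times T$.
If $\tau b - b = a_{\tau}$ for a Galois automorphism $\tau$,
then $\tau t / t = \iota(a_{\tau})^{-1}$.
Hence $\iota_{\ast} \delta(\pi \gamma)$ is the class of $\chi(\gamma)^{-1}$, and
	\begin{equation} \label{eq: Kummer}
		\iota_{\ast} \delta(B(L)) = \chi(G(L)) / T(L)^{n}.
	\end{equation}

The group $G$ has a N\'eron model $\mathcal{N}$ over $O$, locally of finite type
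(\cite[Chapter 10]{BLR90}).
Let $\GG$ be its identity component and put $\mathcal{T} = \Res_{(A' \otimes_{A} O) / O} \Gm^{r}$.

\begin{Prop} \label{prop: Neron}
	The homomorphism $\chi$ extends to $\GG \to \mathcal{T}$.
	For each $\pp \in P$ containing $p$,
	the group $G(K_{\pp}) / \GG(A_{\pp}^{h})$ is finitely generated.
\end{Prop}

\begin{proof}
	A component of $\chi$ is a rational function on the regular scheme $\GG \times_{A} A'$,
	invertible on the generic fiber and equal to $1$ along the identity section.
	The special fibers are integral, so it is a unit.
	This proves the first assertion.

	The second is standard, but we include the argument since the residue field is imperfect.
	It is enough to work over the strict henselization $R$ of $A_{\pp}$, with fraction field $L$.
	Let $\mathcal{B}^{0}$ be the identity component of the N\'eron model of $B$.
	By Hilbert's Theorem 90, $\pi$ has a section on a dense open subset of $B$.
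	Remove the closure of the complement from $\mathcal{B}^{0}$ to obtain an open $\mathcal{U}$
	whose special fiber is non-empty and irreducible.
	The section extends to $\mathcal{U} \to \mathcal{N}$ by the N\'eron property,
	and maps the special fiber into a single component.
	Every element of $\mathcal{B}^{0}(R)$ is a difference of two elements of $\mathcal{U}(R)$.
	Hence $\GG(R) \to \mathcal{B}^{0}(R)$ is surjective.
	Also, the inclusion $T \subset G$ maps $\mathcal{T}(R)$ into $\GG(R)$,
	as $\mathcal{T}$ is smooth with connected fibers.
	Since $B(L) / \mathcal{B}^{0}(R)$ is finite and $T(L) / \mathcal{T}(R)$ is finitely generated,
	the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: torsion}]
	Put
		\[
			H = \{ t \in T(K) \mid t \in \chi(G(K_{\pp})) \text{ for all } \pp \in P \},
			\qquad Q = H / \chi(G(K)).
		\]
	The group $Q$ is killed by $n$.
	The map $\iota_{\ast}$ on $H^{1}(K, B[n])$ is restriction to $K'$, so it has finite kernel.
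	By \eqref{eq: Kummer}, it induces a map $\Sha_{P}(K, B)[n] \to Q$ with finite kernel.
	We show that $Q$ is finite by shrinking $H$ three times.

	First let $H_{0} = H \cap T_{0}$.
	For almost all $\pp$, the variety $B$ has good reduction at $\pp$ and $n$ is invertible there.
	Then $\delta(B(K_{\pp}))$ consists of unramified classes.
	Hence the components of any $t \in H$ have valuation divisible by $n$
	outside a fixed finite set of primes of $A'$.
	Since the class group of $A'$ is finite, the image of $H_{0}$ in $Q$ has finite index.

	Next let $H_{1} \subset H_{0}$ consist of the elements
	lying in $\chi(\GG(A_{\pp}^{h}))$ for every $\pp \in P$ containing $p$.
	By Proposition \ref{prop: Neron}, $H_{0} / H_{1}$ is finitely generated.
	As $n Q = 0$, the image of $H_{1}$ in $Q$ also has finite index.

	Now choose $c$ so large that $1 + p^{c} A' \subset (A'^{\times})^{n}$,
	and define $\Lambda$ with this $c$.
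	Apply Proposition \ref{prop: lift} to $\GG$ and the components of $\chi$
	to obtain $V \subset \GG(\Lambda)$.
	Apply Proposition \ref{prop: open} to $\chi$ and $V$
	to obtain $U \subset \mathcal{T}(\Lambda)$.
	The group $T_{0}$ is profinite and maps continuously to $\mathcal{T}(\Lambda)$.
	Hence a subgroup $H_{2} \subset H_{1}$ of finite index maps into $U$.

	Let $t \in H_{2}$.
	Since $\Lambda$ is the product of the rings $A_{\pp}^{h} / p^{c} A_{\pp}^{h}$,
	the image of $t$ lies in $U \cap \chi(\GG(\Lambda))$, hence in $\chi(V)$.
	So there is $\gamma \in \GG(O) \subset G(K)$ such that $\chi(\gamma) \in T_{0}$
	and $t \chi(\gamma)^{-1}$ is trivial in $\mathcal{T}(\Lambda)$.
	The map $A' / p^{c} A' \to A' \otimes_{A} \Lambda$ is injective because $A'$ is Cohen--Macaulay.
	Therefore
		\[
			t \chi(\gamma)^{-1} \in (1 + p^{c} A')^{r} \subset T(K)^{n} \subset \chi(G(K)).
		\]
	Thus the image of $H_{2}$ in $Q$ is both trivial and of finite index.
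\end{proof}

It remains to bound exponents, and for this Jacobians suffice.

\begin{Prop} \label{prop: Jacobians}
	Let $\Sigma = P$ or $\Omega$.
	Assume that $\Sha_{\Sigma}(K', J)$ has finite exponent
	whenever $K' / K$ is finite and $J$ is the Jacobian of
	a smooth projective geometrically connected curve over $K'$ with a rational point.
	Then $\Sha_{\Sigma}(K, B)$ is finite.
\end{Prop}

\begin{proof}
	For suitable $K'$ and $J$, the variety $B_{K'}$ is a quotient of $J$.
	By Poincar\'e reducibility, multiplication by some $N \ge 1$ on $B_{K'}$ factors through $J$.
	So $\Sha_{\Sigma}(K', B)$ has finite exponent.
	Restriction maps $\Sha_{\Sigma}(K, B)$ into this group, with kernel killed by $[K' : K]$.
	Now apply Theorem \ref{thm: torsion}.
\end{proof}

\section{Brauer groups of regular models}
\label{sec: Brauer}

In the rest of the paper, $C$ denotes a smooth projective geometrically connected curve over $K$
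with a rational point, and $J$ its Jacobian.

\begin{Def}
	A \emph{good model} of $C$ is a regular integral scheme $\CC$, proper over $A$ with generic fiber $C$,
	such that the ideal $I = \mm \Order_{\CC}$ is invertible
	and the reduced closed fiber $Z$ is a strict normal crossing divisor.
\end{Def}

Every integral proper model is dominated by a good one.
To see this, blow up $\mm$, resolve the singularities of the resulting excellent threefold \cite{CP19},
and apply embedded resolution of surfaces \cite{CJS20}.

Fix a good model $\CC$.
The components $Z_{i}$ of $Z$ are smooth projective surfaces over $k$.
Write $\CC_{a} \subset \CC$ for the subscheme defined by $I^{a}$,
and $Z^{(a)}$ for the disjoint union of the $(a + 1)$-fold intersections of the $Z_{i}$.
The group $\Br(\CC)$ is a torsion subgroup of $\Br(C)$.
By purity \cite{Ces19}, a Brauer class of the function field extends to an open subscheme of $\CC$
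as soon as it extends to its local rings of dimension one.

\begin{Prop} \label{prop: coherent}
	There is $j \ge 1$ such that
	$H^{2}(\CC, I^{a + j} / I^{2 a}) \to H^{2}(\CC, I^{a} / I^{2 a})$
	is zero for all sufficiently large $a$.
\end{Prop}

\begin{proof}
	Let $Y$ be the blow-up of $\Spec A$ at $\mm$.
	We have a proper morphism $f \colon \CC \to Y$ with $I = f^{\ast} \Order_{Y}(1)$,
	where $\Order_{Y}(1) = \mm \Order_{Y}$ is ample.
	Since $\CC$ is irreducible of dimension three,
	the fibers of $f$ over non-closed points have dimension at most one.
	So $\mathcal{F} = R^{2} f_{\ast} \Order_{\CC}$ is supported at finitely many closed points.
	It is therefore killed by $\mm^{j}$ for some $j \ge 1$.
	For large $a$, Serre vanishing and the projection formula give
	$H^{2}(\CC, I^{a}) = H^{0}(Y, \mathcal{F}(a))$.
	Hence $H^{2}(\CC, I^{a + j}) \to H^{2}(\CC, I^{a})$ is zero.
	Finally, $H^{2}$ is right exact on coherent sheaves on $\CC$, because $\dim Z = 2$.
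\end{proof}

\begin{Prop} \label{prop: kernel}
	The map $\Br(\CC) \to \bigoplus_{i} \Br(Z_{i})$ has finite kernel.
\end{Prop}

\begin{proof}
	Take $j$ as in Proposition \ref{prop: coherent},
	and $a > j$ so large that its conclusion holds from $a$ on.
	We first show that $\Br(\CC) \to \Br(\CC_{a + j})$ is injective.
	Let $\alpha$ be in the kernel, of order $n$, and lift it to an fppf $\mu_{n}$-gerbe over $\CC$.
	Trivializations of $\alpha$ are line bundles of weight one on this gerbe.
	Choose one, $L$, over $\CC_{a + j}$.

	The obstruction to extending $L$ to $\CC_{2 a}$ lies in $H^{2}(\CC, I^{a + j} / I^{2 a})$.
	Its image in $H^{2}(\CC, I^{a} / I^{2 a})$, which is zero,
	is the obstruction to extending $L|_{\CC_{a}}$ to $\CC_{2 a}$.
	So $L|_{\CC_{a}}$ extends to $\CC_{a' + j}$, where $a' = 2 a - j > a$.
	Repeating this gives compatible trivializations on a cofinal system of thickenings.
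	The gerbe is a proper algebraic stack over $A$,
	so the existence theorem for coherent sheaves \cite{Ols05}
	algebraizes them to a line bundle of weight one.
	Thus $\alpha = 0$.

	The kernel of $\Br(\CC_{a + j}) \to \Br(Z)$ is finite.
	Indeed, filtering the nilradical gives it a finite filtration
	by subquotients of coherent cohomology groups of $Z$, and $k$ is finite.

	Finally, $\Gm$ on $Z$ is resolved by the direct images of $\Gm$
	from $Z^{(0)}$, $Z^{(1)}$ and $Z^{(2)}$.
	Hence the kernel of $\Br(Z) \to \Br(Z^{(0)})$ is an extension of
	a subquotient of $\Pic(Z^{(1)})$ by a quotient of $\Gm(Z^{(2)})$.
	These groups are finitely generated, as $k$ is finite.
	So the kernel in the statement is finitely generated and torsion.
\end{proof}

\begin{Prop} \label{prop: corank}
	For a prime $l \ne p$, the map $V_{l} \Br(\CC) \to \bigoplus_{i} V_{l} \Br(Z_{i})$ is an isomorphism.
\end{Prop}

\begin{proof}
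	It is injective by Proposition \ref{prop: kernel}.
	Write a bar for base change to an algebraic closure of $k$.
	By the Kummer sequence and weights,
	$V_{l} \Br(Z_{i})$ is the space of Frobenius invariants of $H^{2}(\bar{Z}_{i}, \Q_{l}(1))$
	modulo divisor classes.
	The intersection form is non-degenerate on the rational N\'eron--Severi group.
	Hence every element is represented by an invariant class $\xi_{i}$ orthogonal to all divisors.
	Such a family $(\xi_{i})$ restricts to zero on $\bar{Z}^{(1)}$.

	Consider the spectral sequence
		\[
			E_{1}^{a b} = H^{b}(\bar{Z}^{(a)}, \Q_{l}(1))
			\Longrightarrow H^{a + b}(\bar{Z}, \Q_{l}(1)).
		\]
	As $E_{1}^{2 1} = 0$, the group $H^{2}(\bar{Z}, \Q_{l}(1))$ surjects onto $E_{2}^{0 2}$.
	The kernel has weights $-1$ and $-2$.
	So $(\xi_{i})$ lifts to an invariant class, and hence to $H^{2}(Z, \Q_{l}(1))$.
	The latter is $H^{2}(\CC, \Q_{l}(1))$ by proper base change.
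	The image of this lift in $V_{l} \Br(\CC)$ is the required preimage.
\end{proof}

\section{Finiteness for the divisorial valuations}
\label{sec: main}

\begin{Def}
	For $\Sigma = P$ or $\Omega$, define $\Br_{\Sigma}(C)$ to be
	the kernel of $\Br(C) \to \prod_{v \in \Sigma} \Br(C_{K_{v}})$.
\end{Def}

The rational point of $C$ and the Hochschild--Serre spectral sequence give
$\Br(C_{L}) = \Br(L) \oplus H^{1}(L, J)$, functorially in field extensions $L / K$.
By Saito's Hasse principle \cite{Sai86},
the map $\Br(K) \to \prod_{\pp \in P} \Br(K_{\pp})$ is injective.
Therefore
	\begin{equation} \label{eq: Br Sha}
		\Br_{\Sigma}(C) \cong \Sha_{\Sigma}(K, J).
	\end{equation}

\begin{Prop} \label{prop: Omega}
	The group $\Br_{\Omega}(C)$ is contained in the kernel of
	$\Br(\CC) \to \bigoplus_{i} \Br(Z_{i})$.
\end{Prop}

\begin{proof}
	Let $\alpha \in \Br_{\Omega}(C)$, and let $w$ be a codimension one point of $\CC$ outside $C$.
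	Its valuation restricts to a non-trivial discrete valuation $v$ of $K$ centered on $A$.
	If the center has height one, then $v \in P$.
	Otherwise $w$ is the generic point of some $Z_{i}$.
	Its residue field has transcendence degree two over $k$,
	and at most one over the residue field of $v$.
	So $v \in \Omega$ in both cases.

	The fraction field of $\Order_{\CC, w}^{h}$ contains $K_{v}$, so it splits $\alpha$.
	It follows that $\alpha$ extends to $\Order_{\CC, w}$,
	and that the extension vanishes on $\Order_{\CC, w}^{h}$, hence on the residue field of $w$.
	By purity, $\alpha \in \Br(\CC)$.
	Its restriction to the regular scheme $Z_{i}$ is generically zero, hence zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
	By \eqref{eq: Br Sha} and Propositions \ref{prop: kernel} and \ref{prop: Omega},
	the group $\Sha_{\Omega}(K, J)$ is finite.
	This holds over every finite extension of $K$,
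	so Proposition \ref{prop: Jacobians} applies.
\end{proof}

\section{Height one primes and the Tate conjecture}
\label{sec: Tate}

We now compare $\Br_{P}(C)$ with $\Br(\CC)$.
To control wild ramification along $Z$,
we use the following result of Bright and Newton \cite[Theorem A]{BN23}.
Let $L / \Q_{p}$ be finite and $\VV$ a smooth affine $\Order_{L}$-scheme
with geometrically irreducible fibers.
If a class in $\Br(\VV_{L})$ vanishes at every point of $\VV(\Order_{L'})$
for every finite $L' / L$, then it comes from $\Br(\VV)$.

\begin{Prop} \label{prop: unramified}
	There is $N \ge 1$ such that $N \Br_{P}(C) \subset \Br(\CC)$.
\end{Prop}

\begin{proof}
	Let $\alpha \in \Br_{P}(C)$.
	As in Proposition \ref{prop: Omega}, it extends to $\CC \setminus Z$.
	For $\pp \in P$, it vanishes on the regular scheme $\CC \times_{A} A_{\pp}^{h}$,
	and hence at every point of $\CC$ over $\pp$.

	Let $w$ be the generic point of some $Z_{i}$.
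	The largest perfect subfield of its residue field is finite.
	By Epp's theorem \cite{Epp73}, there are a finite extension $L / \Q_{p}$
	and a point $w'$ over $w$ on the normalization $\CC'$ of $\CC \times_{\Z_{p}} \Order_{L}$
	such that a uniformizer of $L$ is a uniformizer at $w'$.
	After an unramified extension of $L$, we can choose an affine neighborhood $\Spec R$ of $w'$
	whose special fiber over $\Order_{L}$ is smooth and geometrically irreducible.
	These choices do not depend on $\alpha$.

	The $p$-adic completion $\hat{R}$ is flat over $\Order_{L}$ with smooth reduction.
	So it is also the completion of a smooth $\Order_{L}$-algebra $R_{0}$ of finite type.
	Let $R_{0}^{h}$ be the henselization of $R_{0}$ along $p$.
	The Fujiwara--Gabber theorem \cite{Fuj95} gives
		\[
			H^{2}(R_{0}^{h}[1 / p], \mu_{n}) \cong H^{2}(\hat{R}[1 / p], \mu_{n})
		\]
	for every $n$.
	Hence the image of $\alpha$ in $\Br(\hat{R}[1 / p])$ comes from some $\alpha_{0} \in \Br(\VV_{L})$,
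	where $\VV$ is a connected smooth affine $\Order_{L}$-scheme with the same $p$-adic completion.
	Both fibers of $\VV$ are geometrically irreducible.

	A point of $\VV(\Order_{L'})$ defines a homomorphism $\hat{R} \to \Order_{L'}$,
	and thus a point of $\CC(\Order_{L'})$.
	The induced map $A \to \Order_{L'}$ is local with image finite over $\Z_{p}$,
	so its kernel is in $P$.
	By the first paragraph, $\alpha_{0}$ vanishes at this point.
	The theorem of Bright and Newton shows that $\alpha_{0} \in \Br(\VV)$.
	So $\alpha$ extends to the completed local ring at $w'$, and hence to the henselian one.
	By corestriction, $[L : \Q_{p}]! \, \alpha$ extends to $\Order_{\CC, w}$.
	There are only finitely many $w$, so purity finishes the proof.
\end{proof}

\begin{Prop} \label{prop: converse}
	For a prime $l \ne p$, we have $\Br(\CC)\{l\} \subset \Br_{P}(C)$.
\end{Prop}

\begin{proof}
	Let $Y$ be proper over a noetherian henselian local ring in which $l$ is invertible,
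	with closed fiber $Y_{0}$ of dimension at most one.
	Then $\Pic(Y) \to \Pic(Y_{0})$ is surjective.
	The Kummer sequence and proper base change therefore show that
	$\Br(Y)\{l\} \to \Br(Y_{0})$ is injective.

	Let $\alpha \in \Br(\CC)\{l\}$ and $\pp \in P$.
	First take $Y$ to be the schematic closure in $\CC$ of the fiber over $\pp$.
	Then $Y_{0}$ is proper of dimension at most one over a finite field,
	so $\Br(Y_{0}) = 0$ (\cite{Gro68}).
	Hence $\alpha$ vanishes on the fiber over $\pp$.
	Next take $Y = \CC \times_{A} A_{\pp}^{h}$.
	We find that $\alpha$ vanishes on $Y$, and so on $C_{K_{\pp}}$.
\end{proof}

Combining \eqref{eq: Br Sha} with Propositions \ref{prop: corank},
\ref{prop: unramified} and \ref{prop: converse}, we obtain the following.

\begin{Thm} \label{thm: corank}
	For every prime $l \ne p$, there is a canonical isomorphism
		\[
			V_{l} \Sha_{P}(K, J) \cong \bigoplus_{i} V_{l} \Br(Z_{i}).
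		\]
\end{Thm}

Recall the theorem of Tate and Milne (\cite{Tat66}, \cite{Mil75}).
For a smooth projective surface $S$ over a finite field,
the Tate conjecture, the finiteness of $\Br(S)$
and the vanishing of $V_{l} \Br(S)$ for one prime $l \ne p$ are equivalent.
The last condition is a birational invariant,
and it may be checked after a finite extension of the base field.

\begin{proof}[Proof of Theorem \ref{thm: Tate}]
	Assume (\ref{item: Tate}).
	Then $\Br(\CC)$ is finite by Proposition \ref{prop: kernel}.
	By \eqref{eq: Br Sha} and Proposition \ref{prop: unramified},
	the group $\Sha_{P}(K, J)$ has finite exponent.
	Proposition \ref{prop: Jacobians} gives (\ref{item: all}),
	which clearly implies (\ref{item: one}).

	Assume (\ref{item: one}).
	Every $A$ is finite over a copy of $\Z_{p}[[t]]$.
	By Weil restriction and Shapiro's lemma,
	$\Sha_{P}(K, B)\{l\}$ is then finite for all $A$ and $B$.
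	Let $S$ be a smooth projective surface over a finite field $k$ of characteristic $p$.
	After extending $k$ and blowing up the base points of a pencil,
	we may assume that $S$ is geometrically connected and fibered over $\mathbb{P}^{1}_{k}$ with a section,
	and that the generic fiber $C_{0}$ is smooth and geometrically connected of genus at least two.

	Let $v$ be the valuation given by the exceptional divisor
	of the blow-up of the closed point of $\Spec W(k)[[t]]$.
	Identify its residue field with $k(\mathbb{P}^{1})$.
	The moduli stack of pointed curves is smooth over $\Z$,
	so $C_{0}$ lifts to a smooth pointed curve over the henselized valuation ring of $v$.
	This lift is defined over the valuation ring $R$ of a finite subextension $K$ of the henselization.
	Let $A$ be the normalization of $W(k)[[t]]$ in $K$, and $C / K$ the generic fiber of the lift.

	The ring $R$ is a local ring of the normalization of the blow-up in $K$.
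	So the smooth curve over $R$ extends to a normal proper model of $C$ over $A$
	whose closed fiber has a component birational to $S$.
	A good model dominating it has a component $Z_{1}$ birational to $S$.
	By Theorem \ref{thm: corank}, we have $V_{l} \Br(Z_{1}) = 0$.
	This proves (\ref{item: Tate}).
\end{proof}

\end{document}
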